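\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=7em]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\vol}{\operatorname{vol}}
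\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title{Computing Coefficients of Jacobi Forms Below the Square Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a randomized algorithm that approximates a single Fourier coefficient of a Jacobi cusp form whose index has odd rank, or of any cusp form of half-integral weight. For squarefree discriminant $D$, it finds the normalized coefficient to within $D^{-\delta}$ in $O(D^{1/2-\delta})$ bit operations, where $\delta>0$ is an absolute constant. The result is unconditional and includes prime $D$. As applications, we approximate central values of quadratic twists in less time than the fourth root of their conductor, and classes of special divisors on modular varieties of orthogonal type.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a Jacobi cusp form of weight $k$, whose index $L$ is the Gram matrix of an even, positive definite lattice of rank $N$. Its Fourier coefficient $c(n,r)$ depends only on $r \bmod L\ZZ^N$ and on the discriminant $D=\det(L)\,(2n-L^{-1}[r])$. Raum's algorithm~\cite{Ra16} produces the Fourier expansion of $\phi$ to any given order. We ask how quickly one coefficient can be found if $\phi$ is fixed and $D$ is large.

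If $N$ is even, the coefficients are governed by Galois representations. If $N$ is odd, they are governed by square roots of central $L$-values, and the fastest known methods evaluate a sum of about $D^{1/2}$ terms. We show that the exponent $\frac12$ can be lowered if one asks for the leading digits. Set $\kappa=k-\frac N2$. We normalize coefficients by dividing them by $D^{(\kappa-1)/2}$, so that their mean square is of order $1$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Fix a Jacobi cusp form $\phi$ with algebraic Fourier coefficients whose index has odd rank, and fix an integer $D_0\ge1$. There is a randomized algorithm which, given $(n,r)$ such that $D/D_0$ is a positive squarefree integer, performs $O(D^{1/2-\delta})$ bit operations and, with probability at least $1-1/D$, returns a number within $D^{-\delta}$ of
\[
  c(n,r)\big/D^{(\kappa-1)/2}.
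\]
The same holds for $c(D)/D^{(\kappa-1)/2}$ if $\sum c(D)q^D$ is a cusp form with algebraic coefficients and of weight $\kappa\in\frac12+\ZZ$ for a congruence subgroup.
\end{theorem}

For example, let $E$ be an elliptic curve over $\QQ$ and let $p$ be a prime. The twist of $E$ by $\QQ(\sqrt p)$ has conductor about $p^2$. We obtain the square root of its central $L$-value to within $p^{-\delta}$ in time $O(p^{1/2-\delta})$; see Section~\ref{sec:applications}.

\subsection{Computing a single coefficient}

In integral weight, Edixhoven, Couveignes, and their coauthors~\cite{EC11} compute the $p$-th coefficient of a fixed form of level $1$ in time polynomial in $\log p$. In half-integral weight, Hecke operators relate only indices in the same square class. They say nothing about the coefficients of squarefree index, which are the ones treated in Theorem~\ref{thm:main}. There are good methods for tabulating all coefficients up to a bound~\cite{MRT06,IW20,Ra16}. For a single one, the best method known to us is to sum over all CM points or closed geodesics of a discriminant of size $D$, which takes $D^{1/2+o(1)}$ steps. By Waldspurger's theorem~\cite{Wa81}, this problem contains the question of how fast the central value of a quadratic twist can be computed, which is discussed by Rodriguez Villegas~\cite{RV06}.

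Savings in the conductor aspect have been obtained for moduli that factor well. Hiary~\cite{Hi14} treats Dirichlet characters of powerful modulus. Vishe~\cite{Vi12} computes the twist of a modular $L$-function by a character of smooth modulus $q$ in time $q^{5/6+o(1)}$. For prime $D$, we know of no earlier algorithm with exponent below $\frac12$ that finds the normalized coefficient of a cusp form even to one decimal place.

\subsection{Integral points on a hyperboloid}

Let $\cQ$ be the set of integral binary quadratic forms $x=[a,b,c]$ of a non-square discriminant $\Delta=b^2-4ac>0$. Let $\cH$ be the hyperboloid of real forms of discriminant $1$, with its invariant measure. In Section~\ref{sec:forms} we express normalized coefficients as linear combinations of $D^{-1/4}S$, where
\begin{equation}\label{eq:S}
  S=S(\Delta,\ov x,W)=\sum_{\substack{x\in\cQ\\ x\equiv\ov x \bmod Q}}W\big(x/\sqrt\Delta\big),
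  \qquad \int_\cH W=0 .
\end{equation}
Here $Q$ is fixed, $\Delta\asymp D$, and $\Delta$ has bounded conductor. That is, it is a fundamental discriminant times a bounded square. We make these assumptions throughout. The notion of complexity in the next statement is explained in Definition~\ref{def:complexity}.

\begin{theorem}\label{thm:hyperboloid}
There are absolute constants $0<\delta<\alpha<\gamma$ such that the following holds. Suppose that in each of the intervals $[D^\alpha,2D^\alpha]$ and $[D^\gamma,2D^\gamma]$ at least one fifth of the primes satisfy $(\frac\Delta p)=1$. Suppose that $W$ has complexity $D^\delta$ and integral zero. Then there is a randomized algorithm (Algorithm~\ref{alg:main}) that performs $O(D^{1/2-\delta})$ bit operations and, with probability at least $1-D^{-2}$, returns a number within $D^{1/4-\delta}$ of $S$.
\end{theorem}

The hypothesis on split primes does not appear in Theorem~\ref{thm:main}, because we are free to choose among three discriminants $\Delta$, and one of them always satisfies it.

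The sum $S$ has about $D^{1/2}$ terms, and its expected size is $D^{1/4}$. Plain random sampling therefore gives no information until as many points have been drawn as there are terms. Our algorithm has three ingredients.

First, we count each form $[a,b,c]$ once for every pair of primes of size $D^\gamma$ that divide $a$. In Section~\ref{sec:fast} we compute sums with this weight to high precision, and with a power saving over the number of their terms. We split Fourier matrices into a part of low rank and a sparse part, and we treat the former by rectangular matrix multiplication.

Second, we average this weight over $H$ changes of basis. The result is a weight $\nu$ of mean $1$ and variance about $1/H$, and only the sum with weight $1-\nu$ is left to sampling. By itself this gains nothing: we need fewer samples by a factor of $H$, but each evaluation of $\nu$ takes $H$ steps.

Third, since each sample now takes $H$ steps anyway, any further work on it that takes fewer than $H$ steps is free. In Section~\ref{sec:averaging} we use this to average the summand over prime ideals of norm about $D^\alpha$. This does not change $S$, and it lowers the variance by a power of $D$.

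These steps draw on earlier ideas. Weights that count prime divisors go back to Tur\'an and Kubilius, and averaging over ideals goes back to Linnik. Bilinear sums over roots of quadratic congruences were estimated by Duke, Friedlander, and Iwaniec~\cite{DFI95}. That Hadamard and Fourier matrices are close to matrices of low rank was discovered by Alman and Williams~\cite{AW17} and by Dvir and Liu~\cite{DL20}. We prove the version that we need by the degree splitting argument of Croot, Lev, and Pach~\cite{CLP17}.

\subsection{Scope of the result}

Theorem~\ref{thm:main} gives the sign and a number of leading digits proportional to $\log D$ of every real coefficient whose normalized size is at least $D^{-\delta/2}$. It does not give the exact value, and it does not decide whether a coefficient vanishes. We do not know whether exact values can be computed with exponent below $\frac12$. The constant $\delta$ that comes out of the proof is extremely small, and the algorithm is not meant for practical use.

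\section{Jacobi forms and binary quadratic forms}\label{sec:forms}

In this section, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:hyperboloid}. We first fix conventions. The parameter $D$ is large, $\eps>0$ is arbitrarily small, and $e(z)=\exp(2\pi iz)$. Exponents written $O(1)$ are absolute. Other implied constants may depend on $\eps$ and on all fixed data. An error is \emph{negligible} if it can be made $O(D^{-B})$ for any fixed $B$. To \emph{compute} a number means to compute it with negligible error, and all arithmetic is done with $O(\log D)$ bits.

An integer of size $D^{O(1)}$ can be factored in expected time $O(D^\eps)$ by~\cite{Di81}. Since $\Delta$ has bounded conductor, the congruence $b^2\equiv\Delta \bmod 4a$ has $O(D^\eps)$ solutions for $0<|a|\le D^{O(1)}$, and they can be listed in expected time $O(D^\eps)$. We call a prime $p$ \emph{split} if $(\frac\Delta p)=1$.

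Let $G=\mathrm{PSL}_2(\RR)$ and $\Gamma=\mathrm{PSL}_2(\ZZ)$. Matrices act on forms by substitution, $x\mapsto x\circ g$. The action of $G$ on $\cH$ is transitive, and the stabilizer of $x_*=[0,1,0]$ consists of the matrices $t_u=\mathrm{diag}(e^{u/2},e^{-u/2})$. For $\xi\in\cH$ choose $g_\xi\in G$ with $\xi\circ g_\xi=x_*$. Given a function $\Psi$ on $G$, set
\[
  \Psi^\flat(\xi)=\int_\RR\Psi(g_\xi t_u)\,du .
\]
We normalize measures so that $\int_\cH\Psi^\flat=\int_G\Psi$.

\begin{definition}\label{def:complexity}
Let $2\le Z\le D^{O(1)}$. A smooth function on $\RR^d$ or on a torus, which may depend on $D$, has complexity $Z$ if it is supported in the ball of radius $O(Z)$, its derivatives of order $j\ge0$ are $O_j(Z^{j+1})$, and its values can be computed in time $O(ZD^\eps)$. We apply this to functions on $\cH$ and on $G$ by extending them homogeneously to $\RR^3$ and $\RR^4$, with a fixed smooth cutoff in the discriminant or determinant.
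\end{definition}

Products, translates by matrices of norm at most $Z$, and the explicit changes of coordinates below turn complexity $Z$ into complexity $Z^{O(1)}$. On a torus, integration by parts shows that frequencies beyond $ZD^\eps$ contribute negligibly. By Poisson summation, the other Fourier coefficients are Riemann sums of mesh $(ZD^\eps)^{-2}$, up to a negligible error. The same is true of integrals over some of the variables. In particular, $\Psi^\flat$ has complexity $Z^{O(1)}$ if $\Psi$ has complexity $Z$. Conversely, if $W$ has complexity $Z$, then $W=\Psi^\flat$ for the function
\begin{equation}\label{eq:lift}
  \Psi(g)=W(x_*\circ g^{-1})\,\rho\big(\log(|ge_1|/|ge_2|)\big)
\end{equation}
of complexity $Z^{O(1)}$. Here $\rho$ is a fixed bump function of integral $1$.

Fix a smooth function $\psi_0\ge0$ on the upper half plane that equals $1$ on the standard fundamental domain, is supported in $|\mathrm{Re}\,z|\le1$, $\mathrm{Im}\,z\ge\frac12$, and depends only on $\mathrm{Re}\,z$ if $\mathrm{Im}\,z\ge1$. Then
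\[
  \psi(g)=\psi_0(gi)\Big/\sum_{g'\in\Gamma}\psi_0(g'gi)
\]
is a partition of unity for the left action of $\Gamma$ on $G$. It is right invariant under rotations.

Let $F$ be a cusp form of weight $2\lambda\ge2$ for $\Gamma(Q)$. Write $C_x$ for the oriented closed geodesic on the modular curve of level $Q$ that is attached to $x$, and set
\[
  I(\Delta,\ov x,F)=\sum_x\int_{C_x}F(z)\,x(z,1)^{\lambda-1}\,dz .
\]
The sum runs over the $\Gamma(Q)$-classes of $x\in\cQ$ with $x\equiv\ov x \bmod Q$. The next statement is a classical form of results by Shintani and Waldspurger.

\begin{proposition}\label{prop:shintani}
Let $f=\sum c(D)q^D$ be a cusp form of weight $\lambda+\frac12\ge\frac32$. Suppose that it lies in an irreducible automorphic representation $\tilde\pi$ that is orthogonal to unary theta series. Then there are positive integers $m$ in infinitely many square classes with the following property. There are $Q$ and finitely many constants $C_i$, classes $\ov x_i \bmod Q$, and cusp forms $F_i$ of weight $2\lambda$ for $\Gamma(Q)$ with algebraic coefficients, such that
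\[
  c(D)=\sum_i C_i\,I(mD,\ov x_i,F_i)
\]
whenever $mD$ is not a square.
\end{proposition}

\begin{proof}
The representation $\tilde\pi$ contains a non-zero holomorphic form with character for some group $\Gamma_0(4N')$. By~\cite[Th\'eor\`eme~3]{Vi77}, its coefficients are not supported on finitely many square classes. Let $m$ be the index of a non-zero coefficient. Consider the theta correspondence for the space of binary forms with the quadratic form $\mathrm{disc}/m$, whose special orthogonal group is $\mathrm{PGL}_2$. Since $\tilde\pi$ has a non-zero $m$-th Fourier coefficient, its lift $\pi$ is non-zero and cuspidal, and $\tilde\pi$ is in turn the lift of $\pi$; see~\cite{Wa80} and the summary in~\cite[Section~3]{BM07}.

The holomorphic forms in $\tilde\pi$ are therefore finite sums of Shintani lifts~\cite{Sh75} of holomorphic forms in $\pi$, taken with respect to arbitrary Schwartz functions at the finite places. After multiplying $m$ by a square, these functions are linear combinations of characteristic functions of residue classes of integral forms. Shintani's formula for the Fourier coefficients of the lift is the asserted one. Finally, the space of cusp forms for $\Gamma(Q)$ has a basis with algebraic coefficients.
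\end{proof}

\begin{lemma}\label{la:unfolding}
Fix $F$ with algebraic coefficients and $\delta>0$. There is a function $W$ of complexity $D^\delta$ and integral zero such that, up to a negligible error,
\[
  I(\Delta,\ov x,F)=i^\lambda\Delta^{(\lambda-1)/2}\,S(\Delta,\ov x,W).
\]
\end{lemma}

\begin{proof}
Let $\tilde F(g)=F(gi)j(g,i)^{-2\lambda}$. We parametrize and orient $C_x$ by $z=g_\xi t_ui$, where $\xi=x/\sqrt\Delta$. Then
\[
  F(z)\,x(z,1)^{\lambda-1}\,dz=i^\lambda\Delta^{(\lambda-1)/2}\,\tilde F(g_\xi t_u)\,du .
\]
A sum $\psi_Q$ of finitely many left translates of $\psi$ is a partition of unity for $\Gamma(Q)$. Unfolding gives the formula with $(\tilde F\psi_Q)^\flat$ in place of $W$.

Now cut off $\psi$ smoothly at $\mathrm{Im}(gi)\asymp D^{\delta'}$, and let $W$ be the resulting function. It has complexity $D^\delta$ if $\delta'>0$ is small. The error is negligible, because $\tilde F$ decays exponentially at the cusps and the geodesics have total length $D^{O(1)}$. The truncated partition of unity is still right invariant under rotations, while $\tilde F$ has weight $2\lambda\ne0$. Hence $\int W=0$.
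\end{proof}

\begin{lemma}\label{la:split}
Fix positive integers $m_1,m_2,m_3$ in distinct square classes. If $D$ is large, then one of the numbers $\Delta=m_iD$ satisfies the hypothesis on split primes in Theorem~\ref{thm:hyperboloid}.
\end{lemma}

\begin{proof}
Consider one of the two intervals, and let $i\ne j$. A proportion $\frac12+o(1)$ of its primes satisfy $(\frac{m_im_j}p)=-1$, and only $O(1)$ of these divide $D$. Each of the others is split for exactly one of $m_iD$ and $m_jD$. Since $\frac25<\frac12$, each interval rules out at most one of the three numbers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theta decomposition~\cite{Zi89}, the coefficients of $\phi$ with given $r\bmod L\ZZ^N$ are the coefficients of a cusp form $f=\sum c(D)q^D$ of weight $\kappa$ for a congruence subgroup. It thus suffices to prove the second statement. We consider only $D$ for which $D/D_0$ is squarefree, and finitely many of them can be read from a table.

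Write $f=f_0+f_1+\dots+f_s$, where $f_0$ is a combination of unary theta series and the other $f_j$ are as in Proposition~\ref{prop:shintani}. If $\kappa=\frac12$, then $f=f_0$ by~\cite{SS77}. The form $f_0$ does not contribute if $D$ is large. For each $j\ge1$, fix three integers $m$ as in the proposition, in distinct square classes. The numbers $mD$ are not squares if $D$ is large. If $mD$ is not a discriminant, then the corresponding sums are empty, and otherwise its conductor is bounded.

Each of the $3^s$ choices expresses the sequence $c(D)$ as a linear combination of finitely many sequences $I(mD,\ov x,F)$. After discarding some of them we may assume that they are linearly independent. The constants in this combination then solve a fixed, invertible system of linear equations, obtained by inserting finitely many values of $D$. Its entries are fixed algebraic numbers and fixed cycle integrals, so the constants can be computed in time $O(D^\eps)$.

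Given $D$, we use Lemma~\ref{la:split} to make a choice for which Theorem~\ref{thm:hyperboloid} applies to all sums. Since $\frac{\kappa-1}2=\frac{\lambda-1}2+\frac14$, Lemma~\ref{la:unfolding} expresses $c(D)/D^{(\kappa-1)/2}$, up to a negligible error, as a fixed linear combination of numbers $D^{-1/4}S$. The theorem follows after halving $\delta$ to absorb constants.
\end{proof}

\section{Equidistribution of binary quadratic forms}\label{sec:equidistribution}

To bound the variance of our algorithm, we need Duke's theorem~\cite{Du88} with polynomial dependence on the level and on the test function. Its deduction from subconvexity is well known~\cite{CU05,ELMV11}. We go through it in order to record this dependence. Write $\cQ(J)$ for the set of forms of discriminant $\Delta$ over $\ZZ/J\ZZ$.

\begin{proposition}\label{prop:duke}
There is an absolute constant $0<\eta<\frac12$, and for each $\Delta$ there are numbers $0\le v(\ov x)\ll D^{1/2+\eps}$ indexed by the forms $\ov x\bmod Q$, such that the following holds. Let $J$ be a product of distinct split primes that do not divide $2Q$, let $y\in\cQ(J)$, and let $W$ have complexity $Z$. Then
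\[
  \sum_{\substack{x\in\cQ\\ x\equiv\ov x\bmod Q,\ x\equiv y\bmod J}}W\big(x/\sqrt\Delta\big)
  =\frac{v(\ov x)}{\#\cQ(J)}\int_\cH W+O\big((JZ)^{O(1)}D^{1/2-\eta}\big).
\]
\end{proposition}

\begin{proof}
Let $\bG=\mathrm{PGL}_2$ act by $x\cdot g=(x\circ g)/\det g$. Set $\bK=\bG(\hat\ZZ)$, and let $\bK(\,\cdot\,)$ denote its principal congruence subgroups. Write $\Delta=f^2\Delta_0$ with $\Delta_0$ fundamental, and let $\chi$ be the character of $\QQ(\sqrt\Delta)$. Let $x_0$ be $f$ times the principal form of discriminant $\Delta_0$, and let $\bT\subset\bG$ be its stabilizer. Choose $g_\infty$ with $x_0\cdot g_\infty=\sqrt\Delta\,x_*$. We give volume $1$ to the image of the local units in each $\bT(\QQ_p)$, and we transport $du$ to $\bT(\RR)$. By the class number formula, $[\bT]=\bT(\QQ)\backslash\bT(\bbA)$ has volume $\asymp D^{1/2}L(1,\chi)$.

By Witt's theorem, the rational forms of discriminant $\Delta$ are the $x_0\cdot g^{-1}$ with $g\in\bG(\QQ)/\bT(\QQ)$. Over $\ZZ_p$, primitive forms of the same discriminant are equivalent under $\bG(\ZZ_p)$. Hence the forms of discriminant $\Delta$ over $\hat\ZZ$ make up the $\bK$-orbits of $x_0\cdot\mathrm{diag}(1,d)$ with $d\mid f$. Those congruent to $\ov x$ make up $O(1)$ orbits of $\bK(Q)$. By Hensel's lemma, the conditions $x\equiv y\bmod J$ cut each of these into $\#\cQ(J)$ orbits of $\bK(QJ)$, all of the same invariant volume.

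Consider one such orbit $x_0\cdot(\bK(QJ)h)^{-1}$. Let $\Psi$ be as in~\eqref{eq:lift}, extended by zero to $\bG(\RR)$, and set
\[
  \Phi(g)=\sum_{g'\in\bG(\QQ)}\big(\Psi\otimes 1_{\bK(QJ)h}\big)(g'g).
\]
This function has compact support modulo $\bG(\QQ)$ and is right invariant under $\bK(fQJ)$. By unfolding, the orbit contributes
\[
  \frac{\vol[\bT]}{\vol\big(\bT(\bbA_f)\cap h^{-1}\bK(QJ)h\big)}\;\Pi(\Phi),
\]
where $\Pi(\Phi)$ is the mean value of $\Phi(tg_\infty)$ over $t\in[\bT]$. The first factor is $O(J^{O(1)}D^{1/2}L(1,\chi))$.

We expand $\Phi$ spectrally. The constant function contributes a fixed multiple of $\vol[\bT]\int W$ times the invariant volume of the orbit. This gives the main term. A non-trivial character of the determinant has period zero unless it is $\chi\circ\det$. That character does not occur, since $\Delta_0$ is large and coprime to $J$.

For each cuspidal representation $\pi$, choose an orthonormal basis of its $\bK(fQJ)$-fixed vectors which consists of pure tensors $\varphi$ that are eigenvectors of the rotations. Waldspurger's formula~\cite[Proposition~7]{Wa85} gives
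\begin{equation}\label{eq:waldspurger}
  |\Pi(\varphi)|^2\asymp
  \frac{L(\frac12,\pi)\,L(\frac12,\pi\otimes\chi)}{D^{1/2}\,L(1,\chi)^2\,L(1,\pi,\mathrm{Ad})}\;\prod_v I_v .
\end{equation}
The $L$-functions are the finite ones. The factor $I_\infty$ is the integral of the matrix coefficient of $\varphi_\infty$ over the diagonal torus. The factor $I_p$ is the integral of that of $\varphi_p$ over $\bT(\QQ_p)$, times a bounded ratio of local $L$-factors. It equals $1$ if $p\nmid 2QJ\Delta$, and it is $O(1)$ if $\bT(\QQ_p)$ is compact. At the remaining primes, $\bT(\QQ_p)$ is conjugate under $\bG(\ZZ_p)$ to the diagonal torus. There, and at infinity, we use the decay of matrix coefficients that follows from the bound $\frac7{64}<\frac12$ towards the Ramanujan conjecture~\cite{Ki03}. It gives $I_\infty\ll1$, and it bounds $I_p$ by a constant times the dimension of the span of $\bG(\ZZ_p)\varphi_p$. Thus $\prod I_v\ll J^{O(1)}D^\eps$.

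Let $C(\pi)$ be the analytic conductor. The subconvex bound~\cite[Theorem~1.1]{MV10} yields $L(\frac12,\pi\otimes\chi)\ll C(\pi)^{O(1)}D^{1/2-4\eta}$ for an absolute $\eta>0$. Further, $L(\frac12,\pi)/L(1,\pi,\mathrm{Ad})\ll C(\pi)^{O(1)}$ by~\cite{HL94}. Therefore
\[
  \Pi(\varphi)\ll (J\,C(\pi))^{O(1)}\,D^{-\eta}\big/L(1,\chi).
\]
For a unitary Eisenstein series induced from $(\omega,\omega^{-1})$, Hecke's unfolding (see~\cite{CU05,ELMV11}) gives~\eqref{eq:waldspurger} with $|L(1,\omega^2)|^2$ in place of $L(1,\pi,\mathrm{Ad})$. The same bound follows from subconvexity for Dirichlet $L$-functions.

The spectral measure of the basis vectors whose weight and Casimir eigenvalue are at most $T$ is $O((JT)^{O(1)})$. Integration by parts bounds the spectral coefficients of $\Phi$ at height $T$ by $O_j((JZ)^{O(j)}T^{-j})$. Summing, with $j$ a large absolute constant, gives the error term.
\end{proof}

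\section{Forms whose leading coefficient has two prescribed factors}\label{sec:fast}

Let $2<M\le D$, and let $\cP$ and $\cP'$ be disjoint sets of primes in $[M,2M]$. For a non-zero integer $a$, set
\[
  d(a)=\#\{(p,p')\in\cP\times\cP' \,:\, pp'\mid a\}.
\]
The aim of this section is to compute sums over $\cQ$ with weight $d(a)$. Inside a fraction, a bar denotes the inverse modulo the denominator.

\begin{lemma}\label{la:rigidity}
For every odd prime $p$ there is a decomposition
\[
  e(uv/p)=\sum_{s=1}^{r}A_p(u,s)B_p(s,v)+E_p(u,v),\qquad u,v\in\ZZ/p\ZZ,
\]
in which $r\ll p^{0.99}$ and each row of $E_p$ has $O(p^{0.99})$ non-zero entries. The entries of $A_p$, $B_p$, and $E_p$ have size $p^{O(1)}$ and can be computed in time $p^{O(1)}D^\eps$.
\end{lemma}

\begin{proof}
Let $n=\lceil\log_2p\rceil$. Write $0\le u,v<p$ with binary digits $u_i,v_i$, and set $w_i=u_i+v_i\in\{0,1,2\}$. With $\zeta=e(\ov2/p)$, we have
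\[
  e(uv/p)=\zeta^{-u^2}\zeta^{-v^2}g(w),\qquad g(w)=\zeta^{(\sum_i2^iw_i)^2}.
\]
It suffices to decompose the matrix $g(w)$. Call $(u,v)$ bad if $u$ and $v$ differ in fewer than $3n/7$ digits. The binary entropy of $\frac37$ is less than $0.986$. Hence the number of bad pairs in each row is at most
\[
  r_0=\sum_{i\le3n/7}\binom ni\ll p^{0.986}.
\]

Expand $g$ on $\{0,1,2\}^n$ in the basis $\prod_iN_{j_i}(w_i)$, where $N_0=1$, $N_1=w-1$, and $N_2=w(w-1)$. Let $g_+$ be the sum of the terms of degree at most $6n/7$. Let $n_0$ and $n_2$ be the numbers of entries of $w$ that equal $0$ and $2$. A basis element vanishes at $w$ unless $j_i=0$ wherever $w_i=1$, and $j_i\le1$ wherever $w_i=0$. Thus only terms of degree at most $n_0+2n_2$ contribute to $g(w)$.

If $(u,v)$ is not bad, then $n_0+n_2\le4n/7$. If in addition $\sum w_i\le n$, then $n_2\le n_0$, so that $n_0+2n_2\le6n/7$ and $g(w)=g_+(w)$. Replacing $w_i$ by $2-w_i$, we find a polynomial $g_-$ of degree at most $6n/7$ that agrees with $g$ if $(u,v)$ is not bad and $\sum w_i>n$.

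Substitute $w_i=u_i+v_i$ in $g_\pm$, and reduce by $u_i^2=u_i$ and $v_i^2=v_i$. Every monomial has degree at most $3n/7$ in the $u_i$ or in the $v_i$. Hence the matrices $g_\pm(w)$ have rank at most $2r_0$. The characteristic functions of $\sum u_i+\sum v_i\le n$ and of its complement have rank at most $n+1$. We obtain a matrix of rank at most $4(n+1)r_0\ll p^{0.99}$ that agrees with $g(w)$ outside the bad pairs. The construction is explicit, and it involves $2^{O(n)}$ numbers of size $2^{O(n)}$.
\end{proof}

We use the following result on rectangular matrix multiplication.

\begin{theorem}[Lotti and Romani~\cite{LR83}]\label{thm:LR}
For every $\eps>0$ there is an integer $j$ such that the product of an $n\times n^j$ matrix and an $n^j\times n$ matrix over $\QQ$ can be computed with $O(n^{j+1+\eps})$ arithmetic operations.
\end{theorem}

Such a product is computed by recursive application of one fixed bilinear identity with rational coefficients. If $n\le D^{O(1)}$ and the entries are integers with $O(\log D)$ bits, then all intermediate results also have $O(\log D)$ bits.

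\begin{lemma}\label{la:trilinear}
Let $R\le D^{O(1)}$. For $1\le i\le R$ and $p\in\cP\cup\cP'$, let $U_{i,p}$ be a list of at most two residues modulo $p$. Let $\omega_i$ and $\omega'_{p,p'}$ be complex numbers of size $D^{O(1)}$. Then
\[
  \sum_{i=1}^R\omega_i\sum_{p\in\cP,\ p'\in\cP'}\omega'_{p,p'}
  \sum_{u\in U_{i,p},\ u'\in U_{i,p'}}e\Big(\frac{u\ov{p'}}p\Big)\,e\Big(\frac{u'\ov p}{p'}\Big)
\]
can be computed in time $O\big((RM^{2-1/200}+M^{O(1)})D^\eps\big)$.
\end{lemma}

\begin{proof}
We tabulate the matrices of Lemma~\ref{la:rigidity} for all primes in question. Write the two exponentials as $X=Y+E$ and $X'=Y'+E'$, where $Y$ and $Y'$ are the parts of low rank. Then
\[
  XX'=EX'+YE'+YY'.
\]
A residue class modulo $p$ meets $[M,2M]$ at most twice. Hence for each $(p,u)$ there are $O(M^{0.99})$ primes $p'$ with $E\ne0$, and we list them in advance. The terms $EX'$ can thus be summed one by one in $O(RM^{1.99})$ steps. The same holds for the terms $YE'$.

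Set $V_{i,(p,s)}=\sum_{u\in U_{i,p}}A_p(u,s)$. The terms $YY'$ contribute
\[
  \sum_{(p,s),\,(p',s')}\omega'_{p,p'}\,B_p(s,\ov{p'})\,B_{p'}(s',\ov p)\;
  \sum_{i=1}^R\omega_i\,V_{i,(p,s)}\,V_{i,(p',s')} .
\]
The inner sums are the entries of the product of an $n\times R$ matrix and an $R\times n$ matrix, where $n\ll M^{1.99}$. We round the entries, separate real and imaginary parts, and cut the range of $i$ into blocks of length $n^j$. Theorem~\ref{thm:LR} with $\eps=\frac1{400}$ then gives the product in $O(Rn^{1+1/400}+n^{O(1)})$ steps. Since $1.99\cdot1.0025<1.995$, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:fast}
There is an absolute constant $0<\sigma<1$ such that the following holds. Let $W$ be a function on $\cH$ of complexity $Z$. Let $Q'\le Z$ be coprime to all primes in $\cP\cup\cP'$, and let $y$ be a form modulo $Q'$. Then
\[
  \sum_{\substack{x=[a,b,c]\in\cQ\\ x\equiv y\bmod Q'}}d(a)\,W\big(x/\sqrt\Delta\big)
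\]
can be computed in expected time $O\big(Z^{O(1)}D^\eps(D^{1/2}M^{-\sigma}+M^{O(1)})\big)$.
\end{proposition}

\begin{proof}
Let $Y=M^\sigma$. We split $W$ smoothly into a part on which $|a|\le2\sqrt\Delta/Y$ and a part on which $|a|\ge\sqrt\Delta/Y$. Note that $a\ne0$, since $\Delta$ is not a square.

On the support of $W$ we have $|b^2-\Delta|=4|ac|\ll|a|Z\sqrt\Delta$, and hence $\big||b|-\sqrt\Delta\big|\ll|a|Z$. For each $a$ there are thus $O(ZD^\eps)$ forms, and we can list them. We sum the first part term by term, in expected time $O(Z^{O(1)}D^{1/2+\eps}/Y)$.

On the second part we eliminate $c$. It becomes $w(a/\sqrt\Delta,b/\sqrt\Delta)$ for a function $w$ on $\RR^2$ of complexity $(ZY)^{O(1)}$. We sum over triples $(x,p,p')$ with $pp'\mid a$. Write
\[
  a=pp'a_1,\qquad b=b_1+2a_1j,\qquad 0\le b_1<2|a_1|,\qquad j\in\ZZ .
\]
Then $c_1=(b_1^2-\Delta)/4a_1$ is an integer, and
\begin{equation}\label{eq:c}
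  pp'c=a_1j^2+b_1j+c_1 .
\end{equation}
Conversely, a triple is obtained from every such $x_1=[a_1,b_1,c_1]\in\cQ$, every $(p,p')$, and every $j$ for which the right hand side of~\eqref{eq:c} is divisible by $pp'$. Since $|a_1|\ll Z\sqrt\Delta/M^2$, there are $R\ll ZD^{1/2+\eps}/M^2$ forms $x_1$ to consider.

We may assume that $M$ exceeds the conductor of $\Delta$, since otherwise summation term by term is fast enough. Then no $p\in\cP\cup\cP'$ divides $x_1$, so the right hand side of~\eqref{eq:c} has at most two roots modulo $p$. We list all $x_1$ and all these roots in expected time $O(RMD^\eps)$, where $R$ now denotes the above bound.

Fix the classes of $j$ and of $pp'$ modulo $Q'$, say $j\equiv j_0$. By~\eqref{eq:c}, the class of $x$ modulo $Q'$ is then determined by $x_1$. We keep only those $x_1$ for which it equals $y$. Given roots $u\bmod p$ and $u'\bmod p'$, the variable $j$ runs through one progression $j_1+pp'Q'\ZZ$. The sum over this progression is $w_{x_1}\big(\frac pM,\frac{p'}M,\frac{j_1}{pp'Q'}\big)$, where
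\[
  w_{x_1}(z,z',\theta)=\sum_{i\in\ZZ}
  w\Big(\frac{zz'M^2a_1}{\sqrt\Delta},\ \frac{b_1+2zz'M^2a_1Q'(\theta+i)}{\sqrt\Delta}\Big).
\]
Multiply this by a fixed cutoff in $(z,z')$ that equals $1$ on $[1,2]^2$ and is supported in $[\frac12,3]^2$. The product vanishes unless $Y^{-1}\ll M^2|a_1|/\sqrt\Delta\ll Z$. It is therefore a function of complexity $(ZY)^{O(1)}$ on the torus $(\RR/4\ZZ)^2\times\RR/\ZZ$. Up to a negligible error, the sum over the progression equals
\[
  \sum_{|h|,|h'|,|h''|\le(ZY)^{O(1)}D^\eps}\hat w_{x_1}(h,h',h'')\;
  e\Big(\frac{hp+h'p'}{4M}\Big)\,e\Big(\frac{h''j_1}{pp'Q'}\Big).
\]
For each $x_1$, the coefficients $\hat w_{x_1}$ can be computed in time $(ZY)^{O(1)}D^\eps$. They do not depend on $p$ and $p'$. By the Chinese remainder theorem,
\[
  \frac{j_1}{pp'Q'}\equiv\frac{u\,\ov{Q'}\,\ov{p'}}p+\frac{u'\,\ov{Q'}\,\ov p}{p'}+\frac{j_0\,\ov{pp'}}{Q'}\pmod 1 .
\]
For fixed frequencies we thus obtain a sum as in Lemma~\ref{la:trilinear}. Its index $i$ runs through the forms $x_1$, and the lists consist of the roots multiplied by $h''\ov{Q'}$. The remaining factors, and the condition on $pp'\bmod Q'$, go into $\omega'_{p,p'}$.

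The second part is hence computed in expected time
\[
  O\big((ZY)^{O(1)}D^\eps(D^{1/2}M^{-1/200}+M^{O(1)})\big).
\]
It remains to choose $\sigma$ so small that $Y^{O(1)}M^{-1/200}\le M^{-\sigma}$.
\end{proof}

\section{Averaging over ideals and over bases}\label{sec:averaging}

Let $S$ be as in~\eqref{eq:S}, where $W$ has complexity $Z$ and integral zero. Let $K$ be a positive power of $D$, let $H$ be a positive integer, and assume that $Z,K,H\le M/3$. Let $\cS$ be the set of split primes in $[K,2K]$. Divide the split primes in $[M,2M]$ into two sets $\cP$ and $\cP'$ whose sizes differ by at most one. We assume that at least one fifth of the primes in each interval are split. Then $\#\cS\gg K/\log K$, and
\[
  \mu=\sum_{p\in\cP}\frac2{p+1},\qquad \mu'=\sum_{p\in\cP'}\frac2{p+1}
\]
are both $\gg1/\log M$. For $x\in\cQ$, set
\[
  \nu(x)=\frac1{H\mu\mu'}\sum_{j=1}^Hd\big(x(1,j)\big).
\]

We next modify the summand of $S$. The group $\Gamma$ acts on pairs of an integral form and an element of $G$ by $g'(x,g)=(x\circ g'^{-1},g'g)$. The quotient
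\[
  \Omega=\Gamma\backslash\{(x,g)\in\cQ\times G \,:\, x\circ g=\sqrt\Delta\,x_*\}
\]
is a finite union of closed orbits of the flow $t_u$. We equip it with the measure $du$. With $\Psi$ as in~\eqref{eq:lift}, define the $\Gamma$-invariant function
\[
  \Phi(x,g)=\sum_{\substack{g'\in\Gamma\\ x\circ g'^{-1}\equiv\ov x\bmod Q}}\Psi(g'g).
\]
It depends on $x$ only modulo $Q$, and it is $O(Z^{O(1)})$. Unfolding shows that
\begin{equation}\label{eq:Phi}
  \int_\Omega\Phi=S
  \qquad\text{and}\qquad
  \int_{\Gamma(Q)\backslash G}\Phi(x,g)\,dg=0\quad\text{for all }x .
\end{equation}

Let $l\in\cS$. The $l+1$ cosets $h\,\mathrm{SL}_2(\ZZ)$ of integral matrices of determinant $l$ correspond to the lines modulo $l$. The form $x\circ h$ is divisible by $l$ if and only if the line is isotropic for $x$. Since $l$ is split, this happens for exactly two cosets. Summing over these two, we set
\[
  (\cA_l\Phi)(x,g)=\frac12\sum_h\Phi\big(l^{-1}x\circ h,\ \sqrt l\,h^{-1}g\big).
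\]
This is the average over the two prime ideals above $l$. Finally, set
\[
  \Phi^\sharp=\frac1{\#\cS}\sum_{l\in\cS}\cA_l\Phi,
  \qquad
  W^\sharp(x,\xi)=\big(\Phi^\sharp(x,\cdot)\,\psi\big)^\flat(\xi),
  \qquad
  W^\sharp(x)=W^\sharp\big(x,x/\sqrt\Delta\big).
\]

\begin{lemma}\label{la:sharp}
\begin{enumerate}[(i)]
\item We have $S=\sum_{x\in\cQ}W^\sharp(x)$.
\item If $W^\sharp([a,b,c])\ne0$, then $|b|\le3\sqrt\Delta$.
\item The function $W^\sharp(x,\xi)$ is an average over $l\in\cS$ of functions that depend on $x$ only modulo $Ql$ and have complexity $(ZK)^{O(1)}$ in $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(x,g)\mapsto(l^{-1}x\circ h,\sqrt l\,h^{-1}g)$ preserves the discriminant and the condition $x\circ g=\sqrt\Delta\,x_*$, and it commutes with the flow. It is inverted by the same map for the adjugate of $h$. It therefore defines a correspondence on $\Omega$ whose two projections have degree $2$ and preserve length. Hence $\int_\Omega\cA_l\Phi=\int_\Omega\Phi$. Inserting the partition of unity $\psi$ and unfolding gives~(i).

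Suppose that $x\circ g=\sqrt\Delta\,x_*$ and $\psi(g)\ne0$, and let $z=gi$. Then
\[
  |b|\le\sqrt\Delta\;|g^{-1}e_1|\,|g^{-1}e_2|=\sqrt\Delta\;|z|/\mathrm{Im}\,z\le\sqrt{5\Delta},
\]
which gives~(ii).

The two cosets depend on $x\bmod l$, and for given $h$ the class of $l^{-1}x\circ h$ modulo $Q$ depends on $x\bmod Q$. If $\Phi(x,g)\ne0$, then all non-zero vectors in $g^{-1}\ZZ^2$ have length $\gg Z^{-O(1)}$. If $\cA_l\Phi(x,g)\ne0$, they thus have length $\gg(ZK)^{-O(1)}$. It follows that
\begin{equation}\label{eq:support}
  \cA_l\Phi(x,g)\,\psi(g)\ne0\quad\Longrightarrow\quad\|g\|\ll(ZK)^{O(1)}.
\end{equation}
On this set, $\cA_l\Phi(x,\cdot)$ is a sum of translates of $\frac12\Psi$ by matrices of norm $(ZK)^{O(1)}$, which can be listed in time $(ZK)^{O(1)}$. This gives~(iii).
\end{proof}

The point of the next proposition is that the savings from $K$ and from $H$ multiply.

\begin{proposition}\label{prop:variance}
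We have
\[
  \sum_{x\in\cQ}|W^\sharp(x)|^2\,\big(1-\nu(x)\big)^2
  \ll\frac{Z^{O(1)}D^{1/2+\eps}}{K^{1/2}H}+M^{O(1)}D^{1/2-\eta}.
\]
\end{proposition}

\begin{proof}
Expand both squares, and the definitions of $W^\sharp$, $\nu$, and $d$. There are $M^{O(1)}$ terms. Each is a function of $x/\sqrt\Delta$ of complexity $M^{O(1)}$ that also depends on $x\bmod QJ$, where $J$ is a product of at most six distinct primes in $\cS\cup\cP\cup\cP'$. We apply Proposition~\ref{prop:duke} to every residue class and collect the main terms. Up to $O(M^{O(1)}D^{1/2-\eta})$, the sum equals
\begin{equation}\label{eq:model}
  \sum_{y\bmod Q}v(y)\int_\cH\EE\Big[|W^\sharp(x,\xi)|^2\,\big(1-\nu(x)\big)^2\Big]\,d\xi .
\end{equation}
Here $x\equiv y\bmod Q$, and the reductions of $x$ modulo the primes $p\in\cS\cup\cP\cup\cP'$ are independent and uniformly distributed in $\cQ(p)$. The two isotropic lines of $x$ modulo $p$ then form a uniformly distributed pair of distinct lines. The two factors in~\eqref{eq:model} are independent, since they involve disjoint sets of primes.

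We begin with the second factor. The event $p\mid x(1,j)$ has probability $\frac2{p+1}$, so that $\EE\nu=1$. Let $j\ne j'$. Since $H<M$, the vectors $(1,j)$ and $(1,j')$ span distinct lines modulo $p$. Both are isotropic with probability $\frac2{p(p+1)}\le(\frac2{p+1})^2$. Consequently,
\[
  \EE\big[d(x(1,j))\,d(x(1,j'))\big]\le
  \begin{cases}
    \mu^2\mu'^2&\text{if }j\ne j',\\
    (\mu+\mu^2)(\mu'+\mu'^2)&\text{if }j=j'.
  \end{cases}
\]
This gives
\begin{equation}\label{eq:nu}
  \EE(1-\nu)^2\le H^{-1}(1+1/\mu)(1+1/\mu')\ll H^{-1}D^\eps .
\end{equation}

We turn to the first factor. By~\eqref{eq:support}, the integral that defines $W^\sharp(x,\xi)$ extends over an interval of length $O(\log D)$. The Cauchy--Schwarz inequality and $0\le\psi\le1$ give
\[
  \int_\cH\EE|W^\sharp(x,\xi)|^2\,d\xi\ll\log D\int_G\EE|\Phi^\sharp(x,g)|^2\,\psi(g)\,dg .
\]
For fixed $y$ and $g$, the variables $\cA_l\Phi(x,g)$ with $l\in\cS$ are independent and $O(Z^{O(1)})$. Their means are
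\[
  (T_l\Phi)(y,g)=\frac1{l+1}\sum_h\Phi\big(l^{-1}y\circ h,\ \sqrt l\,h^{-1}g\big),
\]
where $h$ now runs through all $l+1$ cosets and $l$ is inverted modulo $Q$. Hence
\[
  \EE|\Phi^\sharp(x,g)|^2\ll\frac{Z^{O(1)}}{\#\cS}+\frac1{\#\cS}\sum_{l\in\cS}|T_l\Phi(y,g)|^2 .
\]
In the notation of Section~\ref{sec:equidistribution}, $\Gamma$-invariant functions of $(y,g)$ are the $\bK$-equivariant functions on $\bG(\QQ)\backslash\bG(\bbA)$ with values in the space of functions of $y$. Under this identification, $T_l$ is the usual Hecke operator, divided by its degree. By~\eqref{eq:Phi}, the function $\Phi$ is orthogonal to all one-dimensional automorphic representations. On their complement, $T_l$ has norm $O(l^{-1/2+7/64})$ by~\cite{Ki03}. In particular,
\[
  \sum_y\int_G|T_l\Phi(y,g)|^2\,\psi(g)\,dg\ll l^{-1/2}\sum_y\int_G|\Phi(y,g)|^2\,\psi(g)\,dg\ll Z^{O(1)}K^{-1/2}.
\]
Since $\int_G\psi$ is finite, we find that $\int_\cH\EE|W^\sharp|^2\ll Z^{O(1)}D^\eps K^{-1/2}$. Inserting this, \eqref{eq:nu}, and $v(y)\ll D^{1/2+\eps}$ into~\eqref{eq:model} proves the proposition.
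\end{proof}

\section{Computing a coefficient}\label{sec:algorithm}

We are now ready to choose the parameters. Let $C\ge12$ be an absolute constant that bounds the exponents $O(1)$ in the proof below. With $\eta$ and $\sigma$ as in Propositions~\ref{prop:duke} and~\ref{prop:fast}, set
\[
  \gamma=\frac\eta{2C},\qquad \beta=\frac{\sigma\gamma}{6C},\qquad
  \alpha=\frac\beta{2C},\qquad \delta=\frac\alpha{4C},
\]
and
\[
  Z=D^\delta,\qquad K=D^\alpha,\qquad H=\lceil D^\beta\rceil,\qquad M=D^\gamma .
\]
Let $\cB$ be the set of integers $b\equiv\Delta\bmod2$ with $|b|\le3\sqrt\Delta$.

\begin{algorithm}\label{alg:main}
Given $\Delta$, $\ov x$, and $W$ as in Theorem~\ref{thm:hyperboloid}, the following algorithm approximates $S(\Delta,\ov x,W)$.
\begin{enumerate}[1:]
\item List the sets $\cS$, $\cP$, and $\cP'$ of Section~\ref{sec:averaging}.
\item\label{it:fast} Compute $S_1=\sum_{x\in\cQ}W^\sharp(x)\,\nu(x)$ by means of Proposition~\ref{prop:fast}.
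\item\label{it:draw} Set $R\leftarrow\lceil D^{1/2-2\delta}/H\rceil$. Draw $b_1,\dots,b_R\in\cB$ independently and uniformly.
\item\label{it:sample} For each $b=b_i$, factor $(b^2-\Delta)/4$, and compute
\[
  X(b)=\sum_{ac=(b^2-\Delta)/4}W^\sharp([a,b,c])\,\big(1-\nu([a,b,c])\big).
\]
\item\label{it:mean} Set $S_2\leftarrow\frac{\#\cB}R\sum_{i=1}^RX(b_i)$.
\item Repeat Steps~\ref{it:draw}--\ref{it:mean} a sufficiently large multiple of $\log D$ times. Return the sum of $S_1$ and the median of the values of $S_2$, taken separately for real and imaginary parts.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of correctness of Algorithm~\ref{alg:main}]
By parts~(i) and~(ii) of Lemma~\ref{la:sharp}, the random variable $S_2$ has mean $\sum_{b\in\cB}X(b)=S-S_1$. Each $X(b)$ is a sum of $O(D^\eps)$ terms. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:variance}, the variance of $S_2$ is at most
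\begin{align*}
  \frac{\#\cB}R\sum_{b\in\cB}|X(b)|^2
  &\ll D^{2\delta+\eps}H\sum_{x\in\cQ}|W^\sharp(x)|^2\big(1-\nu(x)\big)^2\\
  &\ll D^{1/2+2\delta+\eps}\big(Z^CK^{-1/2}+M^CD^{-\eta}\big).
\end{align*}
We have $Z^CK^{-1/2}=D^{-C\delta}$ and $M^CD^{-\eta}=D^{-C\gamma}$. Both are at most $D^{-12\delta}$, so the variance is $O(D^{1/2-9\delta})$. By Chebyshev's inequality, $|S_1+S_2-S|\le D^{1/4-2\delta}$ with probability at least $\frac34$. By the Chernoff bound, the output is within $D^{1/4-\delta}$ of $S$ with probability at least $1-D^{-3}$.
\end{proof}

\begin{proof}[Proof of the running time of Algorithm~\ref{alg:main}]
The first step takes time $M^{O(1)}D^\eps$. In Step~\ref{it:fast}, we treat each $l\in\cS$ and each $1\le j\le H$ separately. The substitution $x\mapsto x\circ\left(\begin{smallmatrix}1&0\\ j&1\end{smallmatrix}\right)$ permutes $\cQ$, and it makes $x(1,j)$ the leading coefficient. We then split the sum into classes modulo $Q'=Ql$. By Lemma~\ref{la:sharp}(iii), this expresses $S_1$ in terms of $(KH)^{O(1)}$ sums as in Proposition~\ref{prop:fast}, with functions of complexity $(ZKH)^{O(1)}$. Since $(ZKH)^C\ll D^{\sigma\gamma/2}$ and $M^C\le D^{1/4}$, the expected time for this step is
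\[
  \ll(ZKH)^CD^\eps\big(D^{1/2}M^{-\sigma}+M^C\big)\ll D^{1/2-\sigma\gamma/2+\eps}\ll D^{1/2-2\delta}.
\]

In Step~\ref{it:sample}, a value of $W^\sharp$ is computed in time $(ZK)^CD^\eps\ll HD^\eps$. A value of $\nu$ is computed by factoring the $H$ non-zero integers $x(1,j)$, in expected time $O(HD^\eps)$. Steps~\ref{it:draw}--\ref{it:mean} and their repetitions therefore take expected time $O(RHD^\eps)=O(D^{1/2-2\delta+\eps})$.

To pass from expected time to a fixed bound, we restart the computation of $S_1$ or of $X(b)$ whenever it exceeds twice its expected time, and we give up after $O(\log D)$ attempts. This can be arranged to add at most $D^{-3}$ to the probability of failure. The total time is $O(D^{1/2-\delta})$.
\end{proof}

This proves Theorem~\ref{thm:hyperboloid}, and with it Theorem~\ref{thm:main}.

\section{Central values and special divisors}\label{sec:applications}

In this section, $\delta>0$ is again an absolute constant, and the algorithms are randomized in the sense of Theorem~\ref{thm:main}. We normalize $L$-functions so that their center is $\frac12$.

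\begin{corollary}\label{cor:Lvalues}
Fix a newform $F$ of even weight, arbitrary level, and trivial character. Given a fundamental discriminant $D$, one can approximate $L(\frac12,F\otimes\chi_D)^{1/2}$ to within $|D|^{-\delta}$ in $O(|D|^{1/2-\delta})$ bit operations.
\end{corollary}

\begin{proof}
Divide the fundamental discriminants into finitely many classes, according to their sign and their square classes at the primes that divide twice the level. On each class, either all central values vanish, or Waldspurger's theorem (\cite{Wa81}, see also~\cite[Sections~3 and~4]{BM07}) provides a cusp form $\sum c(n)q^n$ of half-integral weight $\kappa$ and a constant $C_F>0$ such that
\[
  L(\tfrac12,F\otimes\chi_D)=C_F\,\big|c(|D|)\big|^2\big/|D|^{\kappa-1}.
\]
The form can be chosen with algebraic coefficients, because Hecke eigenspaces have such bases. The constant is computed from one non-zero central value. Now apply Theorem~\ref{thm:main} with $D_0\in\{1,4\}$, and decrease $\delta$.
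\end{proof}

The conductor of this $L$-function is about $D^2$. The approximate functional equation takes about $|D|$ steps, and evaluating a period formula term by term takes about $|D|^{1/2}$.

We conclude with the application for which Jacobi forms were computed in~\cite{Ra16}. Let $\cL$ be an even lattice of signature $(2,n)$ and level $N'$, where $n\ge3$ is odd. Let $X_\cL$ be the associated modular variety, and let $Z(m,\mu)$ for $m>0$ and $\mu\in\cL^\#/\cL$ be its special divisors. Write $\mathrm{P}_\cL$ for the span of their classes in the quotient of $\mathrm{Pic}(X_\cL)\otimes\QQ$ by the class of the Hodge bundle. Fix a basis of this finite-dimensional space.

\begin{corollary}\label{cor:divisors}
Fix $\cL$ and $D_0\ge1$. Given $(m,\mu)$ such that $N'm/D_0$ is a squarefree integer, one can approximate the coordinates of $m^{-n/4}Z(m,\mu)$ in $\mathrm{P}_\cL\otimes\RR$ to within $m^{-\delta}$ in $O(m^{1/2-\delta})$ bit operations.
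\end{corollary}

\begin{proof}
By~\cite{Bo99}, the classes $Z(m,\mu)$ are the Fourier coefficients of a vector valued modular form of weight $\kappa=1+\frac n2$, whose constant term is a multiple of the class of the Hodge bundle. Each coordinate on $\mathrm{P}_\cL$ therefore gives a cusp form with rational coefficients. We have $\frac{\kappa-1}2=\frac n4$. Apply Theorem~\ref{thm:main} to its components, after replacing $\tau$ by $N'\tau$, and decrease $\delta$.
\end{proof}

\end{document}
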